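\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\ba}{\mathbf a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\vt}{\bar\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}

\title{Totally positive quantum groups of arbitrary type as locally compact quantum groups}
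\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantize the totally positive part of every split real semisimple Lie group, and its Borel part, as a locally compact quantum group, for every non-zero real $\hbar$. The proof is uniform and includes the five exceptional types. In simply laced types it also covers the strong coupling regime $|\hbar|=1$, $\hbar\neq-1$. At isolated values of $\hbar$ it produces locally compact quantum groups attached to the non-crystallographic Coxeter groups $H_2$, $H_3$, $H_4$ and $I_2(8)$. In all cases the dual of the Borel quantum group is its opposite.
\end{abstract}

\maketitle

\section*{Introduction}

For $q=e^{\pi\ii\hbar}$ with $\hbar$ real, the quantized enveloping algebra of a split real semisimple Lie algebra has representations in which the Chevalley generators are positive self-adjoint operators \cite{PT99,FI14}. These are expected to be unitary representations of a quantization of Lusztig's totally positive semigroup $G^+$ \cite{Lus94}. One wants this quantization to be a locally compact quantum group in the sense of \cite{KV00,KV03}, which means that it must have Haar weights.

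The rank one Borel case goes back to \cite{WZ02,VD01,Ip13}. De Commer, Schrader, Shapiro and Voigt \cite{DSSV25} constructed the quantum Borel group and quantum $G^+$ for $G=SL(N,\R)$. De Commer, Janssens and Malfait \cite{DJM26} then constructed the quantum Borel group in all classical types. They reduce the problem to two properties of a word in the simple roots, called \emph{integrability} and \emph{full exchangeability}. They indicate that their method reaches some exceptional types, but that integrability is unclear for $F_4$ and $E_8$, and that exchangeability needs more work for $G_2$. Both papers assume that $\hbar=b^2$ is real. Faddeev's quantum dilogarithm is also unitary when $|b|=1$, the regime of Virasoro central charge $1<c\le25$. Maz\'a\v c \cite{Maz26} gave evidence that quantum $SL^+(2,\R)$ persists there.

The present paper removes the restriction on the type, and proves existence at strong coupling. Our input is an \emph{admissible datum} (Definition \ref{DefDatum}): a finite Coxeter system with a parameter $b_i$ for each simple root. The following data are admissible.
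\begin{itemize}
\item[(a)] Any Cartan matrix of finite type with symmetrizers $d_i$, and $b_i^2=d_i\hbar$ for any $\hbar>0$. Complex conjugation then gives $\hbar<0$.
\item[(b)] Any simply laced Cartan matrix of finite type, and $b_i=b$ with $|b|=1$, $\mathrm{Re}\,b>0$.
\item[(c)] The types $H_2,H_3,H_4$ with $b_i^2=(1+\sqrt5)/2$, and $I_2(8)$ with $(b_1^2,b_2^2)=(\sqrt2,1+\sqrt2)$.
\end{itemize}
For a Drinfeld--Jimbo algebra of simple type with $\mathrm{Re}\,b>0$, cases (a) and (b) comprise the whole range in which the dilogarithms of all simple roots are unitary.

\begin{mainthm}
Fix an admissible datum.
\begin{enumerate}
\item There is a locally compact quantum group $(M,\Delta)$, generated by self-adjoint operators $h_i,e_i$, whose coproduct is given by \eqref{EqDelta}. For real $b_i$, the operators $K_i=e^{2\pi b_ih_i}$ and $E_i=e^{2\pi b_ie_i}$ satisfy
\[
\Delta(K_i)=K_i\otimes K_i,\qquad \Delta(E_i)=(E_i\otimes1)\boxplus(K_i\otimes E_i),
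\]
where $\boxplus$ is the form sum. The Haar weights, modular element and scaling constant are those of Theorem \ref{TheoLCQG}.
\item The Pontryagin dual of $(M,\Delta)$ is $(M,\Delta^{\op})$. Under this identification the regular representation is an explicit product of quantum dilogarithms and a Gaussian.
\item In the function algebra of the Drinfeld double, the two unipotent parts and the diagonal Cartan part generate a unimodular locally compact quantum group, which we call quantum $G^+$.
\end{enumerate}
\end{mainthm}

As in \cite{DJM26}, we work with the Feigin realization of $U_q(\fb)$ in the quantum torus of a reduced word, and with Berenstein's product formula for the canonical pairing \cite{Ber96}. The maps that change the word quantize Lusztig's transition maps; their cluster descriptions are in \cite{FG06,Ip18}. There are two main new steps.

The first is a single induction that proves exchangeability in all our rank two cases, including $G_2$ and the non-crystallographic ones. It is modelled on the computation of $q$-characters by repeated mutation \cite{HL16}. The second is an asymptotic factorization of the pairing under dilation. In the limit one obtains an analytic version of the twist of \cite{BFZ96} (see \cite{Oya17} for the algebraic quantum twist), and this proves integrability for every reduced word as well as self-duality. Invariance of the Haar weight is then a rank one computation. As in \cite{VD01,Wor03,DSSV25}, it rests on the Fourier transform of the dilogarithm.

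Some questions are not addressed here. We do not prove a Plancherel formula or study the classical limit. Nor do we claim that our list of non-crystallographic data is complete: the folding of $F_4$ suggests an example of type $I_2(12)$, which our argument does not reach.

The \emph{first section} sets up sums of skew-commuting operators. The \emph{second section} treats changes of word. The \emph{third section} contains the asymptotic factorization and the coproduct. The Haar weights are constructed in the \emph{fourth section}, duality is proved in the \emph{fifth}, and quantum $G^+$ is obtained in the \emph{sixth}. \emph{Appendix A} contains the analysis of the dilogarithm.

\textbf{Conventions and notations}: We write $\Ad(S)(x)=SxS^*$, and $\omega_\xi$ for the vector functional of $\xi$. Superscripts $(1),(2),\ldots$ and subscripts such as $U_{13}$ indicate tensor legs. Products run from left to right in increasing order. Sums of self-adjoint operators are closed. A positive operator $A$ is identified with its form $\xi\mapsto\|A^{1/2}\xi\|^2\in[0,\infty]$, and $\boxplus$ is addition of forms.

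\section{Skew-symmetric spaces and sums of generators}

\subsection{Skew-symmetric spaces}\label{SecSkew}

Let $V$ be a finite-dimensional real vector space with a skew-symmetric form $\epsilon$. Its twisted group von Neumann algebra $L(V)$ is generated by unitaries with
\[
e^{2\pi\ii v}e^{2\pi\ii w}=e^{\pi\ii\epsilon(v,w)}e^{2\pi\ii(v+w)}.
\]
We identify $v\in V$ with the self-adjoint generator, and put $\E(v)=e^{2\pi v}$. Then
\begin{equation}\label{EqAd}
\Ad(e^{2\pi\ii v})(w)=w+\epsilon(v,w),\qquad \Ad(e^{\pi\ii v^2})(w)=w+\epsilon(v,w)v,
\end{equation}
also when real constants are added to $v$ and $w$. We use the following standard facts \cite[Sections 4.1 and 5.2]{DSSV25}.
\begin{itemize}
\item One has $L(V\oplus V')=L(V)\vt L(V')$. An injective linear map preserving $\epsilon$ induces a normal embedding. A linear bijection reversing $\epsilon$ induces a $*$-anti-isomorphism.
\item A linear functional $f$ on $V$ defines the \emph{translation} automorphism $v\mapsto v+f(v)$. Integrating over all $f$ gives a normal semifinite faithful (nsf) trace $\tau$. It is invariant under translations, and linear bijections as above preserve it up to a scalar.
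\item For a subspace $Z\subseteq V$, the algebra $L(Z)$ consists of the fixed points of the translations with $f|_Z=0$. Integrating over these gives an operator valued weight $\mathcal E$ with $\tau_V=\tau_Z\circ\mathcal E$, for compatible normalizations.
\end{itemize}
For $d\in V$ we write $\tau_d$ for the nsf weight with density $\E(d)$ with respect to $\tau$.

\subsection{Sums}

Let $b>0$, or let $|b|=1$ and $\mathrm{Re}\,b>0$. Let $\Phi=\Phi_b$ be Faddeev's quantum dilogarithm and $F=1/\Phi$. Both are unimodular on $\R$. Their properties (D1)--(D5) are listed in Appendix \ref{App}. A pair $(v,v')$ of self-adjoint operators is \emph{canonical} if it satisfies the Weyl relations above with $\epsilon(v,v')=1$.

\begin{lemma}\label{LemSum}
Suppose that $(v_k,v_l)$ is canonical for all $1\le k<l\le n$. There is a unique self-adjoint operator $v=v_1\uplus\cdots\uplus v_n$ with
\[
F(t+v)=F(t+v_1)\cdots F(t+v_n),\qquad t\in\R.
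\]
For $n=2$ it is
\begin{equation}\label{EqSum}
v_1\uplus v_2=\Ad F(v_2-v_1)(v_1)=\Ad\Phi(v_1-v_2)(v_2).
\end{equation}
\end{lemma}

\begin{proof}
The function $F$ is continuous, non-constant and has a limit at $-\infty$. Its rational translates therefore separate the points of $\R$, and uniqueness follows by Borel functional calculus.

For $n=2$, apply the pentagon identity (D4) to the pair $(t+v_1,v_2-v_1)$ and take adjoints. This shows that the first expression in \eqref{EqSum} has the required property. It equals the second by (D2) and \eqref{EqAd}.

For general $n$, conjugation by $e^{2\pi\ii tv_n}$ subtracts $t$ from $v_1,\ldots,v_{n-1}$. By uniqueness it subtracts $t$ from $v_1\uplus\cdots\uplus v_{n-1}$. So this operator forms a canonical pair with $v_n$, and we conclude by induction.
\end{proof}

By the spectral theorem, $t$ may be replaced by a self-adjoint operator in another tensor leg. For real $b$ the operation $\uplus$ is the logarithm of a form sum. This follows from the next lemma, which is proved in Appendix \ref{App}. Its first part is taken from \cite{DSSV25}.

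\begin{lemma}\label{LemForm}
Let $b>0$ and $\epsilon(u,w)=\beta$.
\begin{enumerate}
\item If $\beta\in\{b,b^{-1}\}$, then $\Ad\Phi(u)(\E(w))=\E(w)\boxplus\E(w+\beta u)$.
\item If $\beta=2b$ and $b<1$, then $2\E(w+\beta u/2)\le\E(w)\boxplus\E(w+\beta u)$, and
\[
\Ad\Phi(u)(\E(w))=\bigl(\E(w)\boxplus\E(w+\beta u)\bigr)+2\cos(\pi b^2)\,\E(w+\beta u/2)
\]
as forms. The form domain is that of the bracket.
\end{enumerate}
\end{lemma}

Together with \eqref{EqSum}, part (1) gives
\begin{equation}\label{EqFormSum}
\E\bigl(\beta(v_1\uplus\cdots\uplus v_n)\bigr)=\E(\beta v_1)\boxplus\cdots\boxplus\E(\beta v_n),\qquad b>0,\quad\beta=b^{\pm1}.
\end{equation}

\section{Words and moves}

\subsection{Admissible data}

Let $(W,\{s_i\}_{i\in I})$ be a finite Coxeter system with Coxeter matrix $(m_{ij})$ and longest element $w_0$. It acts on a Euclidean space $\fh$ with a basis of \emph{unit} vectors $\alpha_i$, where
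\[
(\alpha_i,\alpha_j)=-\cos(\pi/m_{ij}),\qquad s_i\lambda=\lambda-2(\alpha_i,\lambda)\alpha_i.
\]
We use standard facts on Coxeter groups from \cite{Bou68}.

\begin{defn}\label{DefDatum}
An \emph{admissible datum} is such a system together with numbers $b_i$, each positive or of modulus one with positive real part, subject to the following condition. Whenever $m_{ij}\ge3$, one of the columns below applies, possibly after exchanging $i,j$ and inverting $b_i$ or $b_j$:
\[
\begin{array}{c|c|c|c|c}
m_{ij}=3&m_{ij}=4&m_{ij}=5&m_{ij}=6&m_{ij}=8\\ \hline
b_i=b_j&b_i^2=2b_j^2&b_i^2=b_j^2=\frac{1+\sqrt5}2&b_i^2=3b_j^2&b_i^2=\sqrt2,\ b_j^2=1+\sqrt2
\end{array}
\]
\end{defn}

We fix an admissible datum, and write $\Phi_i,F_i$ for the functions with parameter $b_i$. Put $Q_i=b_i+b_i^{-1}>0$, and define $\Q\in\fh$ by $(\Q,\alpha_i)=Q_i$. Conjugate simple reflections are joined by a path of edges with odd $m_{ij}$, so they have the same $Q_i$. Hence
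\begin{equation}\label{EqQ}
w_0\Q=-\Q.
\end{equation}

\subsection{The quantum torus of a word}

For a word $\bi=(i_1,\ldots,i_\ell)$ in $I$, let $\fn_\bi$ have basis $x_1,\ldots,x_\ell$. Define the linear map $\wt\colon\fn_\bi\to\fh$ by $\wt x_k=\alpha_{i_k}$. Let $\fb_\bi$ be the vector space sum of $\fn_\bi$ and a copy $\{h_\lambda\}$ of $\fh$, with
\[
\epsilon(x_k,x_l)=(\alpha_{i_k},\alpha_{i_l})\ \ (k<l),\qquad\epsilon(x_k,h_\lambda)=(\alpha_{i_k},\lambda),\qquad\epsilon(h_\lambda,h_\mu)=0.
\]
Put $h_i=h_{\alpha_i}$, $N_\bi=L(\fn_\bi)$ and $M_\bi=L(\fb_\bi)$. Using the parameter $b_j$, define
\[
e_j=e_j^\bi=\biguplus_{k:\,i_k=j}x_k,\qquad\text{so that}\qquad F_j(t+e_j)=\prod_{k:\,i_k=j}F_j(t+x_k).
\]
If $j$ does not occur in $\bi$, we read $F_j(t+e_j)$ as $1$.

A concatenation of words gives a linear embedding $\fb_{\bi\bj}\to\fb_\bi\oplus\fb_\bj$. It sends $h_\lambda$ to $h_\lambda^{(1)}+h_\lambda^{(2)}$, a vector $x\in\fn_\bi$ to $x^{(1)}$, and a vector $x\in\fn_\bj$ to $h_{\wt x}^{(1)}+x^{(2)}$. It preserves $\epsilon$, and so induces
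\[
\Delta_{\bi,\bj}\colon M_{\bi\bj}\to M_\bi\vt M_\bj.
\]

\begin{defn}
A \emph{move} $M_\bi\to M_\bj$ is a map $\Ad(S)\circ\phi$ with the following properties.
\begin{itemize}
\item $\phi\colon\fb_\bi\to\fb_\bj$ is injective and linear, preserves $\epsilon$, fixes each $h_\lambda$, and maps $\fn_\bi$ into $\fn_\bj$ preserving $\wt$.
\item $S$ is a unitary in $L(\ker\wt)\subseteq N_\bj$.
\item The map sends $F_j(t+e_j^\bi)$ to $F_j(t+e_j^\bj)$ for all $j\in I$ and $t\in\R$.
\end{itemize}
It is \emph{invertible} if $\phi$ is bijective.
\end{defn}

A move fixes each $h_\lambda$ and maps $N_\bi$ into $N_\bj$. Composites of moves and inverses of invertible moves are moves.

Moves are \emph{local}: a move $M_\bi\to M_\bj$ extends to a move $M_{\ba\bi\ba'}\to M_{\ba\bj\ba'}$ which fixes the basis vectors belonging to $\ba$ and $\ba'$. Indeed, these vectors pair with the middle block only through $\wt$, and $F_j(t+e_j)$ factors over the three blocks.

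By \eqref{EqSum} there is a \emph{doubling move} $M_{(j)}\to M_{(j,j)}$. If $(y,x)$ is the basis of $\fn_{(j,j)}$, it sends the generator of $\fn_{(j)}$ to
\begin{equation}\label{EqDouble}
y\uplus x=\Ad\Phi_j(y-x)(x).
\end{equation}

\subsection{Braid moves}

\begin{theorem}\label{TheoBraid}
For $i\neq j$ there is an invertible move between the words $(j,i,j,\ldots)$ and $(i,j,i,\ldots)$ of length $m=m_{ij}$.
\end{theorem}

\begin{proof}
Let $i_k=i$ for $k$ odd and $i_k=j$ for $k$ even. Write $[k,l]$ for the word $(i_k,\ldots,i_l)$, with basis $x_k,\ldots,x_l$. We construct a move from $[0,m-1]$ to $[1,m]$. For $m=2$, send $x_0$ to $x_2$ and fix $x_1$. Now let $m\ge3$.

\emph{Step 1: linear algebra.} Put $c=2\cos(\pi/m)$. For $m=6$ we may assume $b_j<1$, by exchanging $i,j$ and inverting both parameters if necessary. Define $(\beta_1,\ldots,\beta_{m-1})$ by
\[
\begin{array}{ll}
m=3:\ (b_j,b_i),&m=6:\ (b_j,b_i,2b_j,b_i,b_j),\\
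m=4:\ (b_j,b_i,b_j),&m=8:\ (b_j^{-1},b_i,b_j,2b_i^{-1},b_j,b_i,b_j^{-1}),\\
m=5:\ (b_j^{-1},b_i,b_j,b_i^{-1}),&
\end{array}
\]
and put $\beta_0=\beta_m=0$. Definition \ref{DefDatum} gives
\[
\beta_{k-1}+\beta_{k+1}=c\beta_k,\qquad\beta_{m-k}=\beta_k.
\]
(For $m=5$ and $m=8$, use $c=b_ib_j$.) In $\fn_{[1,m]}$ put
\[
u_l=x_{l+2}-x_l,\qquad y_1=\beta_1x_2,\qquad y_{l+1}=y_l+\beta_{l+1}u_l\qquad(1\le l\le m-2).
\]
Directly from the definitions, and then by induction on $l$,
\begin{align}
\epsilon(u_l,x_k)&=-\delta_{k,l}+c\,\delta_{k,l+1}-\delta_{k,l+2},\label{EqU}\\
\epsilon(y_l,x_k)&=\beta_1(\alpha_j,\alpha_{i_k})+\beta_{l+1}\delta_{k,l}-\beta_l\delta_{k,l+1}.\label{EqY}
\end{align}
Put $x_0=y_{m-1}/\beta_1$. This vector has weight $\alpha_j$, and its $x_m$-coefficient is $1$. Since $\beta_m=0$, it satisfies $\epsilon(x_0,x_k)=(\alpha_j,\alpha_{i_k})$ for $1\le k\le m-1$. This identifies $\fb_{[0,m-1]}$ with $\fb_{[1,m]}$, and is the map $\phi$.

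\emph{Step 2: the unitary.} A dilogarithm of $x_l-x_k$, with $k\equiv l\pmod 2$, will always carry the parameter $b_{i_k}$. For $3\le n\le m$ put
\[
S_n=\Phi(x_n-x_{n-2})\,\Phi(x_n-x_{n-4})\cdots,\qquad T_n=S_nT_{n-1},\qquad T_2=1,
\]
where the last factor of $S_n$ is $\Phi(x_n-x_1)$ or $\Phi(x_n-x_2)$. Note that $T_{n-1}$ commutes with $x_n$, and that $T_{m-1}$ commutes with $x_0$. We will show that $S=T_m^*T_{m-1}$ defines a move.

First, $\Ad T_n(e_i^{[1,n]})=x_1$ for $2\le n\le m$. Indeed, by induction $\Ad T_{n-1}(e_i^{[1,n]})$ equals $x_1$ for $n$ even and $x_1\uplus x_n$ for $n$ odd. The factor $\Phi(x_n-x_1)$ conjugates the latter to $x_1$ by \eqref{EqSum}, and all other factors commute with $x_1$. Hence $\Ad S(e_i^{[0,m-1]})=e_i^{[1,m]}$.

For $m=3$ we have $x_0=x_2+u_1$ and $S=\Phi(x_0-x_2)^*$, so $\Ad S(x_0\uplus x_2)=x_2$ by \eqref{EqSum}. This settles $m=3$, for real and non-real parameters. From now on $m\ge4$, so $b_i$ and $b_j$ are real.

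\emph{Step 3: the generator $e_j$.} By \eqref{EqY}, $\epsilon(u_l,y_l)=\beta_{l+1}$. So Lemma \ref{LemForm} gives
\[
B_l:=\Ad\Phi(u_l)(\E(y_l))=\E(y_l)\boxplus\E(y_{l+1}),\qquad1\le l\le m-2,
\]
with one exception. If $m\in\{6,8\}$ and $l+1=a:=m/2$, there is an additional term $\kappa\E(y_*)$, where $y_*=(y_{a-1}+y_a)/2$ and $|\kappa|<2$. We claim that for $2\le n\le m$,
\begin{equation}\label{EqZ}
Z_n:=\Ad T_n\bigl(\E(\beta_1e_j^{[1,n]})\bigr)=\E(y_1)\boxplus\cdots\boxplus\E(y_{n-1}),
\end{equation}
where $\kappa\E(y_*)$ is to be added if $m\in\{6,8\}$ and $n-1\ge a$. This extra term is always dominated by $\E(y_{a-1})\boxplus\E(y_a)$ and does not affect the form domain.

The case $n=2$ is trivial. Assume the claim for $n-1$. By \eqref{EqFormSum}, $Z_n$ is the conjugate by $S_n$ of $Z_{n-1}$ if $n$ is odd, and of $Z_{n-1}\boxplus\E(\beta_1x_n)$ if $n$ is even. Group the terms of this form as follows:
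\begin{enumerate}
\item[(i)] $\E(y_1)\boxplus\E(\beta_1x_n)=\E(\beta_1(x_2\uplus x_n))$, if $n$ is even;
\item[(ii)] the blocks $B_l$ with $1\le l\le n-4$ and $l\equiv n\pmod2$;
\item[(iii)] the term $\E(y_{n-2})$;
\item[(iv)] the term $\kappa\E(y_*)$, if it is present and $a\equiv n\pmod2$. For the other parity it is contained in $B_{a-1}$.
\end{enumerate}
Write $v_k=x_n-x_k$ for $k\equiv n\pmod2$ and $1\le k\le n-2$. By \eqref{EqY},
\begin{equation}\label{EqV}
\epsilon(v_k,y_l)=\beta_{l+1}\delta_{k,l}-\beta_l\delta_{k,l+1},\qquad l\le n-2.
\end{equation}

Conjugation by $S_n$ sends (i) to $\E(y_1)$, as in Step 2.

For $l$ as in (ii), \eqref{EqU} gives $\epsilon(u_l,v_k)=\delta_{k,l}+\delta_{k,l+2}$, and $v_l=u_l+v_{l+2}$. The pentagon identity then reads
\[
\Phi(v_{l+2})\Phi(v_l)\Phi(u_l)=\Phi(u_l)\Phi(v_{l+2}).
\]
Thus $S_n\Phi(u_l)=\Phi(u_l)S_n'$, where $S_n'$ is $S_n$ with the factor $\Phi(v_l)$ omitted. By \eqref{EqV}, $S_n'$ commutes with $y_l$. So $B_l$ is fixed.

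By \eqref{EqV} and $v_{n-2}=u_{n-2}$, the term (iii) is sent to $B_{n-2}$. Finally, in case (iv) we have $2\epsilon(v_k,y_*)=(\beta_{a+1}-\beta_{a-1})\delta_{k,a}=0$, so this term is fixed. Adding up the images proves \eqref{EqZ}.

Now $Z_m=\E(\beta_1x_0)\boxplus Z_{m-1}$, and $x_0$ commutes with $T_{m-1}$. By \eqref{EqFormSum},
\[
\Ad T_m\bigl(\E(\beta_1e_j^{[1,m]})\bigr)=\Ad T_{m-1}\bigl(\E(\beta_1e_j^{[0,m-1]})\bigr).
\]
Taking logarithms gives $\Ad S(e_j^{[0,m-1]})=e_j^{[1,m]}$.
\end{proof}

\begin{cor}\label{CorMoves}
Let $\bi,\bj$ be reduced words for $w_0$, and let $\ba$ be any word. There is an invertible move $M_\bi\to M_\bj$, and there is a move $M_\bi\to M_{\ba\bi}$.
\end{cor}

\begin{proof}
Any two reduced words for $w_0$ are connected by braid relations, so the first claim follows from locality. For each $j$, some reduced word for $w_0$ begins with $j$. Passing to it, doubling its first letter and passing back gives a move $M_\bi\to M_{j\bi}$. Iterate, using locality.
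\end{proof}

\begin{remark}
Here is the origin of case (c); it is not used in the proofs. The exponents $b_i$ and $b_i^{-1}$ make each simple root behave like two. For the values in (c), the resulting diagrams are those of the foldings $A_4\to H_2$, $D_6\to H_3$, $E_8\to H_4$ (see \cite{MP93}) and $B_4\to I_2(8)$.
\end{remark}

\section{The pairing and the coproduct}

\subsection{The pairing of two words}

Let $\{\lambda_r\}$ be an orthonormal basis of $\fh$. In $M_\bi\vt M_\bj$ define
\[
U_{\bi,\bj}=\Theta\,\Gamma,\qquad
\Theta=\prod_{(k,l):\ i_k=j_l}F_{i_k}\bigl(x_k^{(1)}+x_l^{(2)}\bigr),\qquad
\Gamma=\exp\Bigl(-2\pi\ii\sum_rh_{\lambda_r}^{(1)}h_{\lambda_r}^{(2)}\Bigr).
\]
The product is taken in any total order refining the componentwise order on pairs. The choice does not matter, because the factors of incomparable pairs commute. By \eqref{EqAd}, for $x$ in $\fn_\bi$ or $\fn_\bj$ respectively,
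\begin{equation}\label{EqGamma}
\Ad\Gamma(x^{(1)})=x^{(1)}+h^{(2)}_{\wt x},\qquad\Ad\Gamma(x^{(2)})=x^{(2)}+h^{(1)}_{\wt x}.
\end{equation}

\begin{lemma}\label{LemPair}
We have $(U_{\bi,\bj})_{21}=U_{\bj,\bi}$ and
\[
(\Delta_{\bi,\bi'}\otimes\id)U_{\bi\bi',\bj}=(U_{\bi,\bj})_{13}(U_{\bi',\bj})_{23}.
\]
For every move $\mu\colon M_\bi\to M_{\bi'}$ we have $(\mu\otimes\id)U_{\bi,\bj}=U_{\bi',\bj}$.
\end{lemma}

\begin{proof}
The first claim is clear. For the second, order the pairs by $k$ first and use \eqref{EqGamma}. Ordering them by $l$ first gives
\begin{equation}\label{EqThetaE}
\Theta=\prod_lF_{j_l}\bigl(e_{j_l}^{(1)}+x_l^{(2)}\bigr),
\end{equation}
which proves the third.
\end{proof}

\subsection{Asymptotic factorization}

Let $\bi$ be any reduced word, of length $\ell$. Drop $\bi$ from the notation, and write $U=U_{\bi,\bi}$. Put $\bar x_k=x_k-h_{i_k}$, and let $\bar N\subseteq M$ be generated by the $\bar x_k$. Since $\epsilon(\bar x_k,\bar x_l)=\epsilon(x_k,x_l)$, there is an isomorphism
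\[
\iota\colon\bar N\to N,\qquad\bar x_k\mapsto-x_k.
\]
Let $\vartheta_t$ be the translation of $M$ that sends each $x_k$ to $x_k+t$ and fixes each $h_\lambda$. Finally put
\[
\Omega=\prod_{n=1}^\ell\ \prod_{k<n:\ i_k=i_n}F_{i_n}(x_k-x_n)\in N.
\]

\begin{prop}\label{PropTwist}
There are unitaries $C_t\in M\vt M$, converging $*$-strongly to $\Omega\otimes\Omega$ as $t\to+\infty$, such that
\begin{equation}\label{EqTwist}
(\id\otimes\vartheta_t)\bigl(U^*(1\otimes a)U\bigr)=C_t^*(\iota(a)\otimes1)C_t,\qquad a\in\bar N.
\end{equation}
In particular the left side tends strongly to $\rho(a)\otimes1$, where $\rho=\Ad(\Omega^*)\circ\iota$ is an isomorphism of $\bar N$ onto $N$.
\end{prop}

\begin{proof}
Write $x_k$ and $y_k$ for $x_k^{(1)}$ and $x_k^{(2)}$, and put $z_k=x_k+y_k+t$. We have
\[
\Theta_t:=(\id\otimes\vartheta_t)\Theta=\prod_{i_k=i_l}F(x_k+y_l+t).
\]
Order the pairs in groups according to $n=\max(k,l)$. Within a group, first take the pairs $(k,n)$ with $k<n$, then the pairs $(n,k)$ with $k<n$, and last $(n,n)$.

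By (D2), the diagonal factor is $F(z_n)=G_n\Phi(-z_n)$, where $G_n$ is a scalar multiple of $e^{-\pi\ii z_n^2}$. Move all the $G_n$ to the left, so that $\Theta_t=G_1\cdots G_\ell\,A_t$. In this process each remaining factor of the $n$-th group is transformed by $\gamma_\ell\cdots\gamma_n$, where
\[
\gamma_k(w)=\Ad G_k^*(w)=w+\epsilon(z_k,w)z_k.
\]

Consider an off-diagonal pair, so $k<n$ and $i_k=i_n$. Then
\[
\gamma_n(x_k+y_n+t)=x_k-x_n,\qquad\gamma_n(x_n+y_k+t)=y_k-y_n,
\]
and both vectors are fixed by the later $\gamma$'s.

For the diagonal, give $z_l$ the weight $\alpha_{i_l}$. On the span of $z_1,\ldots,z_{k-1}$ we have $\gamma_k(w)=w-2(\alpha_{i_k},\wt w)z_k$. So $\gamma_\ell\cdots\gamma_n(z_n)$ is a linear combination of the $z_l$, with coefficients independent of $t$, of weight $s_{i_\ell}\cdots s_{i_{n+1}}\alpha_{i_n}$. This is a positive root, because $\bi$ is reduced. Hence $\gamma_\ell\cdots\gamma_n(z_n)$ is a fixed vector plus a positive multiple of $t$. As $\Phi(-\infty)=1$, the corresponding factor of $A_t$ tends $*$-strongly to $1$. Therefore $A_t\to\Omega\otimes\Omega$.

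Next let $\bar y_n=y_n-h^{(2)}_{i_n}$. Then $\epsilon(z_k,\bar y_n)$ is $0$ for $k<n$ and $-1$ for $k=n$. Moreover $\epsilon(z_k,x_n+h_{i_n}^{(2)})=0$ for $k>n$. By \eqref{EqGamma},
\[
\gamma_\ell\cdots\gamma_1(\bar y_n+t)=-x_n-h_{i_n}^{(2)}=\Ad\Gamma(-x_n).
\]
So conjugation by $(G_1\cdots G_\ell)^*$ sends $1\otimes\vartheta_t(a)$ to $\Gamma(\iota(a)\otimes1)\Gamma^*$. This gives \eqref{EqTwist} with $C_t=\Gamma^*A_t\Gamma$. Finally, $\Gamma$ commutes with $\Omega\otimes\Omega$, since $\Omega$ is built from vectors of weight zero.
\end{proof}

\begin{cor}\label{CorGen}
Let $\bi$ be reduced. If $\mathcal A\subseteq M$ is a von Neumann subalgebra with $U\in\mathcal A\vt M$, then $\mathcal A=M$. In particular, $M$ is generated by the $h_\lambda$ and the $e_j$.
\end{cor}

\begin{proof}
Proposition \ref{PropTwist} gives $N=\rho(\bar N)\subseteq\mathcal A$. Then $\Gamma=\Theta^*U\in\mathcal A\vt M$, so the $h_\lambda$ are affiliated with $\mathcal A$. The last claim follows from \eqref{EqThetaE}.
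\end{proof}

\subsection{The coproduct}

From now on $\bi$ is a reduced word for $w_0$, and $M=M_\bi$. By Corollary \ref{CorGen} the moves of Corollary \ref{CorMoves} are unique. We use them to identify the algebras of all reduced words for $w_0$.

For a word $\ba$, let $\delta_\ba\colon M\to M_\ba\vt M$ be the move $M_\bi\to M_{\ba\bi}$ followed by $\Delta_{\ba,\bi}$. It is the unique normal $*$-homomorphism with
\begin{equation}\label{EqDelta}
h_\lambda\mapsto h_\lambda^{(1)}+h_\lambda^{(2)},\qquad
F_j(t+e_j)\mapsto F_j\bigl(t+e_j^{(1)}\bigr)\,F_j\bigl(t+h_j^{(1)}+e_j^{(2)}\bigr).
\end{equation}
Put $\Delta=\delta_\bi\colon M\to M\vt M$, so that $\Delta(e_j)=e_j^{(1)}\uplus(h_j^{(1)}+e_j^{(2)})$. Evaluating on generators gives
\begin{equation}\label{EqCoass}
(\Delta_{\ba,\ba'}\otimes\id)\delta_{\ba\ba'}=(\id\otimes\delta_{\ba'})\delta_\ba,\qquad(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta.
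\end{equation}
By Lemma \ref{LemPair},
\begin{equation}\label{EqBichar}
(\Delta\otimes\id)U=U_{13}U_{23},\qquad(\id\otimes\Delta)U=U_{12}U_{13}.
\end{equation}

\begin{remark}
For real $b_j$, \eqref{EqFormSum} turns \eqref{EqDelta} into the formulas of the Main Theorem, and $E_j$ is the form sum of the operators $X_k=\E(b_jx_k)$ with $i_k=j$. In case (a), with Cartan matrix $(a_{ij})$, these satisfy $X_lX_k=q^{d_{i_k}a_{i_ki_l}}X_kX_l$ for $k<l$ on Gaussian vectors. So there $K_j$ and $E_j$ act through Feigin's homomorphism, and satisfy the relations of $U_q(\fb)$ \cite{Ber96}. In type $A_n$, the word $(1,\ldots,n)(1,\ldots,n-1)\cdots(1)$ identifies $(M,\Delta)$ with $(L_\hbar(B_{n+1}^+),\hat\Delta)$ of \cite{DSSV25}.
\end{remark}

\section{Quantized Borel groups as locally compact quantum groups}

\subsection{The left Haar weight}

Define $\deg\colon\fb_\bi\to\fh$ by $\deg x_k=\alpha_{i_k}$ and $\deg h_\lambda=\lambda$. Its kernel has basis $\bar x_1,\ldots,\bar x_\ell$. The number $\epsilon(\bar x_k,x_l)$ is $2(\alpha_{i_k},\alpha_{i_l})$ for $k<l$, is $1$ for $k=l$, and is $0$ for $k>l$. Hence there is a unique $d\in\fb_\bi$ with
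\begin{equation}\label{EqD}
\deg d=0,\qquad\epsilon(d,x)=(\Q,\wt x)\quad\text{for all }x\in\fn_\bi.
\end{equation}
Solving the triangular system gives
\begin{equation}\label{EqA}
d=\sum_ka_k\bar x_k,\qquad a_k=(\Q,s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}).
\end{equation}
Indeed, these numbers satisfy $s_{i_l}\cdots s_{i_1}\Q=\Q-2\sum_{k\le l}a_k\alpha_{i_k}$. Taking $l=\ell$ and using \eqref{EqQ}, we also find $\sum_ka_k\alpha_{i_k}=\Q$.

Put $\varphi=\tau_d$. \emph{Up to a scalar, $\varphi$ does not depend on the reduced word.} For if $\Ad(S)\circ\phi$ is an invertible move, then $\phi$ preserves the conditions \eqref{EqD}, and these conditions show that $d$ commutes with $S$.

\begin{prop}\label{PropInv}
Let $\ba$ be a non-empty word and $\omega$ a normal state on $M_\ba$. If $a\in M$ and $\varphi(a^*a)<\infty$, then
\[
\varphi\bigl((\omega\otimes\id)\delta_\ba(a^*a)\bigr)=\varphi(a^*a).
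\]
\end{prop}

\begin{proof}
We use the following observation twice. For positive $X\in\mathcal B(H_1\otimes H_2)\vt M$, the map $\xi\mapsto\varphi((\omega_\xi\otimes\id)X)$ is a lower semicontinuous quadratic form. Suppose it equals $C\|\xi\|^2$, with $C<\infty$, for all $\xi=\xi_1\otimes\xi_2$ with $\xi_1,\xi_2$ in given dense subspaces. By polarization the same holds on the span of these vectors. By semicontinuity the form is then bounded, so the equality holds for all $\xi$.

This observation and \eqref{EqCoass} reduce the proposition, by induction on the length of $\ba$, to the case $\ba=(j)$. We may then choose $\bi$ to begin with $j$. Write $x=x_1$, $\Phi=\Phi_j$, $F=F_j$ and $Q=Q_j$. Let $y$ be the generator of $\fn_{(j)}$, and put $z=y-h_j$. By \eqref{EqDouble},
\[
\delta_{(j)}=\Ad\Phi\bigl(z^{(1)}-x^{(2)}\bigr)\circ\delta^0,\qquad\delta^0(v)=h^{(1)}_{\deg v}+v^{(2)}\quad(v\in\fb_\bi).
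\]

Write points of $\fh$ as $\mu=r\alpha_j+\mu'$ with $\mu'\perp\alpha_j$. Represent $M_{(j)}$ faithfully on $L^2(\fh)$, with $h_\lambda$ acting as multiplication by $(\lambda,\mu)$ and $z=\frac1{2\pi\ii}\partial_r$. Then $\delta^0(a)$ is the function $\mu\mapsto\theta_\mu(a)$, where $\theta_\mu$ is the translation $v\mapsto v+(\deg v,\mu)$. We have $\theta_\mu(x)=x+r$, and $\varphi\circ\theta_\mu=\varphi$ because $\deg d=0$.

Take $\xi(\mu)=\xi_1(r)\xi_2(\mu')$, with $\xi_1$ in the space $\mathcal G$ of Appendix \ref{App}, and put
\[
g_r(x)=\int F(s+r-x)\,\hat\xi_1(s)\,e^{2\pi\ii sr}\,ds.
\]
For a vector $\zeta$ in the second leg, $F(z^{(1)}-x^{(2)})(\xi\otimes\zeta)$ is the function $\mu\mapsto\xi_2(\mu')\,\theta_\mu(g_r(x))\zeta$. Therefore
\begin{equation}\label{EqInv1}
\varphi\bigl((\omega_\xi\otimes\id)\delta_{(j)}(a^*a)\bigr)=\|\xi_2\|^2\int\varphi\bigl(g_r(x)^*a^*a\,g_r(x)\bigr)\,dr.
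\end{equation}

Write $\tau=\sum_n\omega_{\zeta_n}$ in the standard representation of $M$. Then $\varphi(f^*f)=\sum_n\|e^{\pi d}f^*\zeta_n\|^2$ for all $f\in M$. In particular each $a^*\zeta_n$ lies in the domain of $e^{\pi d}$.

By \eqref{EqD} the pair $(d/Q,x)$ is canonical. By Lemma \ref{LemKey}, $g_r$ is entire and bounded on horizontal strips. So for $\zeta$ in the domain of $e^{\pi d}$,
\[
e^{\pi d}g_r(x)^*\zeta=g_r(x+\ii Q/2)^*e^{\pi d}\zeta.
\]
The same lemma gives $\int|g_r(x+\ii Q/2)|^2dr=\|\xi_1\|^2$ for every real $x$. Hence
\[
\int\|e^{\pi d}g_r(x)^*\zeta\|^2\,dr=\|\xi_1\|^2\,\|e^{\pi d}\zeta\|^2.
\]
Take $\zeta=a^*\zeta_n$ and sum over $n$. This shows that \eqref{EqInv1} equals $\|\xi\|^2\varphi(a^*a)$, and the initial observation finishes the proof.
\end{proof}

\subsection{The right Haar weight and the modular data}

\begin{theorem}\label{TheoLCQG}
The pair $(M,\Delta)$ is a locally compact quantum group. With $a_k$ as in \eqref{EqA} and $d_0=\sum_ka_kx_k$, its left and right Haar weights are
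\[
\varphi=\tau_{d_0-h_\Q},\qquad\psi=\tau_{d_0}.
\]
Its modular element is $\E(h_\Q)$, and its scaling constant is $\nu=e^{2\pi(\Q,\Q)}$.
\end{theorem}

\begin{proof}
We have $d=d_0-h_\Q$, and left invariance is the case $\ba=\bi$ of Proposition \ref{PropInv}.

Let $\bi^\op$ be the reversed word. The map
\[
\fb_\bi\to\fb_{\bi^\op},\qquad h_\lambda\mapsto-h_\lambda,\quad x_k\mapsto\bar x_{\ell+1-k}
\]
reverses $\epsilon$, so it defines a $*$-anti-automorphism $R$ of $M$. By \eqref{EqAd} and Lemma \ref{LemSum},
\[
R(e_j)=\Ad(e^{\pi\ii h_j^2})(e_j)=e_j-h_j.
\]
Both $\Delta\circ R$ and $(R\otimes R)\circ\Delta^\op$ send $F_j(t+e_j)$ to
\[
F_j\bigl(t+e_j^{(1)}-h_j^{(1)}-h_j^{(2)}\bigr)\,F_j\bigl(t+e_j^{(2)}-h_j^{(2)}\bigr),
\]
and they agree on the $h_\lambda$. So they are equal, and $\varphi\circ R$ is right invariant.

By \eqref{EqA} for $\bi^\op$, the weight $\varphi\circ R$ is proportional to $\tau_{d'}$, where
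\[
d'=\sum_k(\Q,s_{i_\ell}\cdots s_{i_{k+1}}\alpha_{i_k})\,x_k.
\]
Now $s_{i_\ell}\cdots s_{i_{k+1}}\alpha_{i_k}=-w_0s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$, so $d'=d_0$ by \eqref{EqQ}.

Finally, $\epsilon(d_0,d)=-(\Q,\Q)$. The Connes cocycle is therefore
\[
[D\psi:D\varphi]_t=e^{2\pi\ii td_0}e^{-2\pi\ii td}=e^{\pi\ii t^2(\Q,\Q)}\,\E(h_\Q)^{\ii t}.
\]
As $\E(h_\Q)$ is group-like, this identifies the modular element and the scaling constant \cite{KV00}.
\end{proof}

\begin{remark}
In type $A_n$ one finds $(\Q,\Q)=Q^2\binom{n+2}3$, in agreement with \cite{DSSV25}, where the reciprocal scaling constant of the dual is computed. In rank one $\nu=e^{2\pi Q^2}$. Since $Q<2$ exactly when $b$ is not real, the strongly coupled rank one Borel groups are not isomorphic to those at real $\hbar$.
\end{remark}

\section{Left regular representation and duality}

Let $\mathbb W\in M\vt\hat M$ be the left regular representation of $(M,\Delta)$. It satisfies $(\Delta\otimes\id)\mathbb W=\mathbb W_{13}\mathbb W_{23}$ and $(\id\otimes\hat\Delta)\mathbb W=\mathbb W_{13}\mathbb W_{12}$.

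Enlarge $\fb_\bi$ to a space $\tilde\fb$ by adding a copy $\{p_\lambda\}$ of $\fh$, with
\[
\epsilon(h_\mu,p_\lambda)=(\mu,\lambda),\qquad\epsilon(x_k,p_\lambda)=\epsilon(p_\mu,p_\lambda)=0.
\]
Regard $M$ as a subalgebra of $L(\tilde\fb)$. The linear map $\sigma\colon\fb_\bi\to\tilde\fb$ given by $x_k\mapsto-\bar x_k$ and $h_\lambda\mapsto p_\lambda$ is injective and preserves $\epsilon$. So
\[
\pi=\sigma\circ\Ad\Omega\colon M\to L(\tilde\fb)
\]
is a second normal embedding. It satisfies $\pi|_N=\rho^{-1}$ and $\pi(h_\lambda)=p_\lambda$.

\begin{prop}\label{PropHeis}
For all $a\in M$ we have $U^*(1\otimes\pi(a))U=(\id\otimes\pi)\Delta(a)$. In particular, $(\pi\otimes\id)U$ is a multiplicative unitary.
\end{prop}

\begin{proof}
For $a\in\bar N$ put $\alpha(a)=U^*(1\otimes a)U$. By \eqref{EqGamma} we have $\Gamma^*\Theta\Gamma\in\bar N\vt\bar N$ and $\Gamma^*(1\otimes\bar N)\Gamma\subseteq M\vt\bar N$. Hence $\alpha(\bar N)\subseteq M\vt\bar N$. By \eqref{EqBichar},
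\[
(\Delta\otimes\id)\alpha(a)=(\id\otimes\alpha)\alpha(a).
\]
Apply $\vartheta_t$ to the third leg. By \eqref{EqTwist}, the two sides become
\[
(\Delta\otimes\id)\bigl(C_t^*(\iota(a)\otimes1)C_t\bigr)\qquad\text{and}\qquad(C_t^*)_{23}\bigl((\id\otimes\iota)\alpha(a)\otimes1\bigr)(C_t)_{23}.
\]
Letting $t\to+\infty$ gives $\Delta(\rho(a))=(\id\otimes\rho)\alpha(a)$. This is the required identity on $N$.

The operator $p_\lambda^{(2)}$ commutes with $\Theta$, and $\Gamma^*p_\lambda^{(2)}\Gamma=h_\lambda^{(1)}+p_\lambda^{(2)}$. So the identity also holds for the $h_\lambda$, and hence on $M$. The pentagon equation follows from it and \eqref{EqBichar}.
\end{proof}

\begin{theorem}\label{TheoDual}
There is an isomorphism $(\hat M,\hat\Delta)\cong(M,\Delta^\op)$ that carries $\mathbb W$ to $U$.
\end{theorem}

\begin{proof}
Let $\mathbb V$ be the right regular representation, so $\Delta(a)=\mathbb V(a\otimes1)\mathbb V^*$, and put $X=\mathbb V_{21}$. By \cite{KV03}, $X$ is conjugate to $\mathbb W$ by a unitary acting on the second leg. In particular $(\Delta\otimes\id)X=X_{13}X_{23}$.

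Put $X^\pi=(\pi\otimes\id)X$. Proposition \ref{PropHeis} gives $U_{12}^*X^\pi_{23}U_{12}=X_{13}X^\pi_{23}$. On the other hand, \eqref{EqBichar} gives $\mathbb V_{12}U_{13}\mathbb V_{12}^*=U_{13}U_{23}$. After rearranging and relabelling legs, these identities become
\[
X^\pi_{23}\,U_{12}\,(X^\pi_{23})^*=U_{12}X_{13}=U_{32}^*\,X_{13}\,U_{32}.
\]
Thus $U_{12}$ and $\mathbb W_{13}$ are conjugate by a unitary acting on the last two legs. This yields an isomorphism between the von Neumann algebras generated by the second legs of $\mathbb W$ and of $U$, and it carries $\mathbb W$ to $U$. The first algebra is $\hat M$. The second is $M$, by Corollary \ref{CorGen} and $U_{21}=U$. By \eqref{EqBichar} the isomorphism carries $\hat\Delta$ to $\Delta^\op$.
\end{proof}

\section{Quantum $G^+$ as a locally compact quantum group}

We use the following result of Baaj and Vaes \cite[Sections 5 and 8]{BV05}. For a locally compact quantum group $(M,\Delta)$, the algebra $D=M\vt\hat M$ with
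\[
\Delta_D(a\otimes a')=\mathbb W_{32}\,\Delta(a)_{13}\,\hat\Delta(a')_{24}\,\mathbb W_{32}^*
\]
is a unimodular locally compact quantum group, the \emph{Drinfeld double}. Its Haar weight $\varphi_D$ is the tensor product of the left Haar weight of $M$ and the right Haar weight of $\hat M$.

By Theorems \ref{TheoLCQG} and \ref{TheoDual}, in our situation $D=L(\fb_\bi\oplus\fb_\bi)$ and
\[
\Delta_D(a\otimes a')=\Ad(\Theta_{23}\Gamma_{23})\bigl(\Delta(a)_{13}\Delta(a')_{42}\bigr),\qquad\varphi_D=\tau_{d^{(1)}+d^{(2)}}.
\]

\begin{defn}
Let $\mathfrak g\subseteq\fb_\bi\oplus\fb_\bi$ be spanned by the two copies of $\fn_\bi$ and the vectors $h_\lambda^{(1)}+h_\lambda^{(2)}$. We put $P=L(\mathfrak g)\subseteq D$.
\end{defn}

Note that $d^{(1)}+d^{(2)}\in\mathfrak g$. Let $\varphi_P$ be the weight $\tau_{d^{(1)}+d^{(2)}}$ on $P$.

\begin{theorem}\label{TheoG}
We have $\Delta_D(P)\subseteq P\vt P$, and $(P,\Delta_D)$ is a unimodular locally compact quantum group with Haar weight $\varphi_P$.
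\end{theorem}

\begin{proof}
Moves preserve the algebras $N_\bi$. So $\Delta(N)$ lies in the algebra generated by the $x_k^{(1)}$ and the $h_{i_k}^{(1)}+x_k^{(2)}$. By \eqref{EqGamma}, conjugation by $\Gamma_{23}$ maps $\Delta(N)_{13}$ and $\Delta(N)_{42}$ into the algebra generated by
\[
x_k^{(1)},\qquad h_{i_k}^{(1)}+h_{i_k}^{(2)}+x_k^{(3)},\qquad x_k^{(4)},\qquad h_{i_k}^{(3)}+h_{i_k}^{(4)}+x_k^{(2)}.
\]
This algebra lies in $P\vt P$. Moreover $\Gamma_{23}$ commutes with all $h_\lambda^{(r)}$, and $\Theta_{23}\in P\vt P$. Hence $\Delta_D(P)\subseteq P\vt P$.

For $\mu\in\fh$, let $\chi_\mu$ be the translation of $D$ that fixes $\mathfrak g$ and adds $(\lambda,\mu)$ to $h_\lambda^{(1)}$. By Section \ref{SecSkew}, $P$ is the fixed point algebra of $\chi$, and $\mathcal E=\int\chi_\mu\,d\mu$ satisfies $\varphi_D=\varphi_P\circ\mathcal E$. We claim that
\begin{equation}\label{EqCentral}
\Delta_D\circ\chi_\mu=(\id\otimes\chi_\mu)\circ\Delta_D=(\chi_\mu\otimes\id)\circ\Delta_D.
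\end{equation}
On $P$ all three maps equal $\Delta_D$. On $h_\lambda^{(1)}$ they agree because $\Delta_D(h_\lambda^{(1)})=\Ad\Theta_{23}(h_\lambda^{(1)}+h_\lambda^{(3)})$ and $\Theta_{23}\in P\vt P$. This proves \eqref{EqCentral}.

Let $a\in P_+$ with $\varphi_P(a)<\infty$. Choose $f\in C_c(\fh)$ with $f\ge0$ and $\int f=1$. View $f$ as a function of the commuting operators $h_\lambda^{(1)}$, and put $a'=a^{1/2}fa^{1/2}\in D_+$. Then $\mathcal E(a')=a$. For a normal state $\omega$ on $D$, \eqref{EqCentral} gives
\[
(\omega\otimes\id)\Delta_D(a)=\mathcal E\bigl((\omega\otimes\id)\Delta_D(a')\bigr).
\]
Therefore
\[
\varphi_P\bigl((\omega\otimes\id)\Delta_D(a)\bigr)=\varphi_D\bigl((\omega\otimes\id)\Delta_D(a')\bigr)=\varphi_D(a')=\varphi_P(a).
\]
Every normal state on $P$ extends to $D$, so $\varphi_P$ is left invariant. The same argument in the other leg gives right invariance.
\end{proof}

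Theorems \ref{TheoLCQG}, \ref{TheoDual} and \ref{TheoG} together prove the Main Theorem. In type $A$ with real $\hbar$, $P$ is the algebra that defines $SL_\hbar^+(N,\R)$ in \cite[Section 8]{DSSV25}.

\begin{remark}
The whole construction depends on $b_i$ only through $Q_i$. For a simple type, normalize $d_i\in\{1,r\}$ with $r$ the lacing number. Then $b_i^{-2}=(r/d_i)(r\hbar)^{-1}$. So quantum $G^+$ at $\hbar$ coincides with the quantum group of the Langlands dual root system at $(r\hbar)^{-1}$.
\end{remark}

\appendix

\section{The quantum dilogarithm}\label{App}

Let $b>0$, or let $|b|=1$ and $\mathrm{Re}\,b>0$, and put $Q=b+b^{-1}$. For $|\mathrm{Im}\,z|<Q/2$ one defines
\[
\Phi(z)=\Phi_b(z)=\exp\Bigl(\frac14\int_{\R+\ii0}\frac{e^{-2\ii zw}}{\sinh(bw)\sinh(w/b)}\,\frac{dw}w\Bigr).
\]
We use the Fourier transform $\hat f(w)=\int f(t)e^{-2\pi\ii wt}dt$. The following properties are in \cite[Section 6]{FKV01}. For real $b$ see also \cite{Wor00,Rui05} and \cite[Appendices A and B]{DSSV25}.
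\begin{itemize}
\item[(D1)] $\Phi_b=\Phi_{1/b}$ is meromorphic. Its poles are the points $\ii(Q/2+mb+n/b)$ with $m,n\in\mathbb Z_{\ge0}$, and its zeros are their negatives. It satisfies $\overline{\Phi(z)}\,\Phi(\bar z)=1$.
\item[(D2)] $\Phi(z)\Phi(-z)=\zeta_0\,e^{\pi\ii z^2}$ with $|\zeta_0|=1$. Also $\Phi(z)\to1$ as $\mathrm{Re}\,z\to-\infty$, uniformly on horizontal strips.
\item[(D3)] $\Phi(z-\ii\beta/2)=(1+e^{2\pi\beta z})\,\Phi(z+\ii\beta/2)$ for $\beta=b^{\pm1}$.
\item[(D4)] $\Phi(p)\Phi(x)=\Phi(x)\Phi(p+x)\Phi(p)$ for every canonical pair $(p,x)$.
\item[(D5)] The Fourier transform of the tempered distribution $\Phi$ is the boundary value, from the upper half plane, of
\[
\hat\Phi(w)=\zeta_1\,e^{-\pi\ii w^2}\,\Phi(\ii Q/2-w),\qquad|\zeta_1|=1.
\]
\end{itemize}

\begin{proof}[Proof of Lemma \ref{LemForm}]
By the Stone--von Neumann theorem we may take $u=x$ and $w=-\frac\beta{2\pi\ii}\partial_x$ on $L^2(\R)$. The domain $\mathcal D$ of $e^{\pi w}$ is the Hardy space of the strip $0<\mathrm{Im}\,z<\beta/2$, and $e^{\pi w}\xi=\xi(\cdot+\ii\beta/2)$. Bounded holomorphic functions on a neighbourhood of the closed strip preserve $\mathcal D$.

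Let $\chi$ be holomorphic near the closed strip, of at most exponential growth there, and unimodular on $\R$. For $\xi\in\mathcal D$ we claim that, in $[0,\infty]$,
\begin{equation}\label{EqHardy}
\|e^{\pi w}\chi\xi\|^2=\int|\chi(x+\ii\beta/2)|^2\,|\xi(x+\ii\beta/2)|^2\,dx.
\end{equation}
Indeed, $\chi(z)e^{-sz^2}$ is bounded on the strip for $s>0$, so $e^{\pi w}$ acts on $e^{-sx^2}\chi\xi$ by the shift. If the integral is finite, let $s\to0$ and use that $e^{\pi w}$ is closed. If instead $\chi\xi\in\mathcal D$, cancel the Gaussian factor.

Take $\chi=e^{-\pi\ii tz^2/\beta}$ with $t\in\R$. By \eqref{EqAd} and \eqref{EqHardy}, the form of $\E(w+tu)$ on $\mathcal D$ is the integral of $|\xi(x+\ii\beta/2)|^2$ against $e^{2\pi tx}$.

Now take $\chi=1/\Phi$. The form of $\Ad\Phi(u)(\E(w))$ on $\mathcal D$ is the integral of $|\xi(x+\ii\beta/2)|^2$ against
\[
\frac{\Phi(x-\ii\beta/2)}{\Phi(x+\ii\beta/2)}=
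\begin{cases}1+e^{2\pi\beta x},&\beta=b^{\pm1},\\ 1+2\cos(\pi b^2)e^{\pi\beta x}+e^{2\pi\beta x},&\beta=2b,\end{cases}
\]
by (D1) and (D3). In both cases $\beta<Q$, so $\Phi$ is bounded and holomorphic near the closed strip. Hence the form domain $\Phi\mathcal D$ is contained in $\mathcal D$. The lemma follows, since $2e^{\pi\beta x}\le1+e^{2\pi\beta x}$ and, in case (2), $|\cos(\pi b^2)|<1$.
\end{proof}

Let $\mathcal G$ be the span of the functions $e^{-As^2+Bs}$ with $A,B\in\mathbb C$ and $\mathrm{Re}\,A>0$. It is dense in $L^2(\R)$ and stable under the Fourier transform.

\begin{lemma}\label{LemKey}
For $\xi\in\mathcal G$ and $r\in\R$, the function
\[
g_r(x)=\int F(s+r-x)\,\hat\xi(s)\,e^{2\pi\ii sr}\,ds
\]
extends to an entire function that is bounded on horizontal strips. For every $x\in\R$,
\[
\int|g_r(x+\ii Q/2)|^2\,dr=\|\xi\|^2.
\]
\end{lemma}

\begin{proof}
Let $f\in\mathcal G$. By (D5), for small $\varepsilon>0$,
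\[
(\Phi*f)(r)=\int_{\R+\ii\varepsilon}\hat\Phi(w)\hat f(w)e^{2\pi\ii wr}\,dw.
\]
By (D1) and (D2) we may move the contour to $\varepsilon=Q/2$. So $e^{\pi Qr}(\Phi*f)(r)$ has Fourier transform $\hat\Phi(w+\ii Q/2)\hat f(w+\ii Q/2)$. For real $w$ we have $|\hat\Phi(w+\ii Q/2)|=e^{\pi Qw}$. The Fourier transform of $e^{\pi Qr}f(r-\ii Q/2)$ therefore has the same modulus, and
\begin{equation}\label{EqIso}
\int e^{2\pi Qr}|(\Phi*f)(r)|^2\,dr=\int e^{2\pi Qr}|f(r-\ii Q/2)|^2\,dr.
\end{equation}

In the definition of $g_r$, substitute $s=x-r-t$ and use $F(-t)=\bar\zeta_0e^{-\pi\ii t^2}\Phi(t)$. This gives
\[
g_r(x)=\bar\zeta_0\,e^{2\pi\ii rx-\pi\ii r^2}\,(\Phi*f_x)(-r),\qquad f_x(s)=\hat\xi(x+s)e^{-\pi\ii s^2}.
\]
The right side is entire in $x$ and bounded on horizontal strips. Applying \eqref{EqIso} to $f_{x+\ii Q/2}\in\mathcal G$, we obtain
\[
\int|g_r(x+\ii Q/2)|^2dr=\int e^{2\pi Qr}\,|\hat\xi(x+r)|^2\,\bigl|e^{-\pi\ii(r-\ii Q/2)^2}\bigr|^2\,dr=\int|\hat\xi(x+r)|^2dr=\|\xi\|^2.\qedhere
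\]
\end{proof}

\end{document}
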